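# Stochastic Scheduling with Release Dates: A Constant-Size Kernel and a PTAS for One Machine and for Shops

Claude

*Autonomous unpublished manuscript*

**Abstract.** Möhring, Schulz and Uetz [MSU99] gave a 3-approximation for minimizing the expected weighted completion time of nonpreemptive stochastic jobs with release dates on one machine. The deterministic problem has had an approximation scheme since 1999 [ABC+99]. For arbitrary distributions, the best known ratio against the optimal adaptive policy is 2 [Sch08, Jäg23].

Our first result is structural. Small stochastic jobs can be merged and split almost without changing the value of the optimal adaptive policy, so every normalized instance is close to one with a constant number of jobs. Our second result is a polynomial time approximation scheme (PTAS) for the single-machine problem, with no assumption on variances or tails. The scheme also covers stochastic flow shops, open shops and job shops with a fixed number of machines and of operations per job, for both expected weighted completion time and expected makespan.

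## 1 Introduction

In stochastic scheduling, the processing time of a job is drawn from a known distribution and is learned only by running the job. A solution is a *policy*, which decides from its observations so far what to start next, or whether to wait. The benchmark is the policy of least expected cost.

Consider one machine and the total weighted completion time. If all jobs are present at time zero, it is optimal to order them by weight over expected processing time [Rot66]. Release dates break this rule, since a job started now may block the machine when a more valuable one arrives. The resulting problem, $1\mid r_j\mid \mathbb E[\sum w_jC_j]$, is strongly NP-hard even without randomness [LRB77]. Its deterministic case has a PTAS [ABC+99], but for random processing times only constant factors have been obtained.

The same gap appears in shop scheduling, where each job visits several machines. The deterministic problems have approximation schemes when the numbers of machines and of operations per job are fixed. To our knowledge, no scheme was known for arbitrary distributions, even for the makespan of a two-machine flow shop. We close both gaps.

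### 1.1 Our Results

We consider shops with $m$ machines and at most $\mu$ operations per job, where $m$ and $\mu$ are constants. One machine is the case $m=\mu=1$. Processing times are independent and have arbitrary, explicitly given, finite distributions. We call a computation *efficient* if it takes time $f(\varepsilon)\cdot|I|^{O(1)}$, where $|I|$ is the input length and the exponent does not depend on $\varepsilon$.

#### 1.1.1 A Constant-Size Kernel

An instance is *normalized* if its total expected processing time, its total weight and its release dates are all at most 1.

**Theorem 1.1.** *Given $\varepsilon>0$ and a normalized instance $I$, one can efficiently compute an instance $I'$ with $|\mathrm{OPT}(I)-\mathrm{OPT}(I')|\le\varepsilon$ whose number of jobs is bounded by a function of $\varepsilon$, $m$ and $\mu$.*

#### 1.1.2 PTAS

**Theorem 1.2.** *Consider stochastic shop scheduling with release dates and fixed $m$ and $\mu$, with objective $\mathbb E[\sum_j w_jC_j]$ or $\mathbb E[C_{\max}]$. For every $\varepsilon>0$, one can efficiently compute a policy of expected cost at most $(1+\varepsilon)\mathrm{OPT}$. The policy can be executed efficiently.*

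**Corollary 1.3.** *The problem $1\mid r_j\mid\mathbb E[\sum w_jC_j]$ has an efficient PTAS.*

The policy is randomized, as is the previous 2-approximation. The function $f$ is a tower of exponentials of fixed height, so the scheme is not practical.

Under standard complexity assumptions, the deterministic special cases limit what more can be asked. Strong NP-hardness rules out a fully polynomial scheme on one machine. For the makespan there is no PTAS if $m$ is part of the input [WHH+97], or if $m=2$ and $\mu$ is unbounded [MS11].

### 1.2 Our Techniques

The earlier single-machine policies order the jobs using their expected sizes. Good decisions depend on more. Let job 1 have release date 0, weight 1 and expected size 1, and let job 2 have release date 1, weight 2 and size 0. Waiting for job 2 costs 4. Starting job 1 at once costs 3 if its size is deterministic, but $5-2q$ if its size is $1/q$ with probability $q$ and 0 otherwise.

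**Challenge 1: many time scales.** In the deterministic setting, a long job cannot finish early, and this makes schedules local in time. A stochastic job of large expected size may almost always finish at once. We instead assign each job a time scale from a lower bound on the optimum, and separate distant scales by shifting. It then suffices to solve normalized instances with a small additive error.

**Challenge 2: rare, very long outcomes.** These can carry a constant share of the cost, so they cannot be truncated. We show that a policy may turn greedy after a fixed time. A very long operation then delays only the jobs that still need its machine. Its cost is linear in its length, so the whole tail can be replaced by one atom with the same contribution to the mean.

**Challenge 3: merging jobs under an adaptive policy.** The optimal policy may react to every small job, and each small job may block a machine. We simulate a policy for one instance on another in a constant number of rounds. Each round plans ahead as if no small job will block, and then runs a matching batch of real operations. If one of them blocks, we rewind the simulation and report a corresponding outcome to the simulated policy. This argument is symmetric. It shows both that merging loses little and that a policy for the merged instance can be carried out.

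### 1.3 Related Work

**Prior work.** After [MSU99], stochastic scheduling with release dates was studied by Megow, Uetz and Vredeveld [MUV06] and by Schulz [Sch08]. Jäger [Jäg23] showed that on one machine Schulz's policies have ratio 2 with randomization and about 2.618 without. He also obtained smaller constants when the coefficients of variation are bounded. These three papers allow jobs to arrive online, whereas our scheme needs the instance in advance. Results on stochastic shops mostly concern special distributions or models, such as two-machine flow shops with exponential times [Tal67] and flow shops with random reentry [ABP26].

**Related techniques.** Deterministic approximation schemes are known for flow shops [Hal98], open shops [SW98] and job shops [JSS03, FJM03]. We borrow three devices from deterministic scheduling: a pigeonhole gap between large and small jobs [SW98, JSS03], merging small jobs with similar profiles [FJM08], and a shifted geometric partition of the jobs [SW00]. Cutting an adaptive policy into blocks within which a significant event is unlikely is due to Bhalgat, Goel and Khanna [BGK11], and was developed in [LY13, FLX18]. Those papers probe one item at a time. Our simulation must also handle concurrent machines, precedence within jobs, and outcomes that are revealed gradually.

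**Additional related work.** For total completion time on parallel identical machines, the known ratio for general distributions is not constant [IMP15]. Approximation schemes exist for Bernoulli jobs, in polynomial time for a constant number of sizes [AHSU25] and in quasi-polynomial time in general [Hwa26]. Our results do not apply to that model, because each of our operations has a prescribed machine.

### 1.4 Organization

Section 2 defines the model and states three basic lemmas. Section 3 proves the simulation theorem. Section 4 derives Theorems 1.1 and 1.2. Appendices A and B contain the proofs omitted from Sections 2 and 4.

## 2 Model and Preliminaries

There are $m$ machines and $n$ jobs. Job $j$ has a release date $r_j\ge0$, a weight $w_j\ge0$, and a partially ordered set of between 1 and $\mu$ operations. Total orders give job shops and flow shops, and empty orders give open shops. Operation $o$ has a prescribed machine and a random *size* $X_o\ge0$. All sizes are independent, and all data are rational.

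An unstarted operation is *available* if its job is released, its predecessors are finished, and no operation of its job is running. A policy may start available operations on idle machines at any time, one after another. A started operation runs without interruption, and one of size zero finishes at once. Decisions may depend on the completions observed so far and on private randomness. We allow a policy to sample from explicit rational distributions. The *age* of an operation is the time since it started.

Let $C_j$ be the completion time of job $j$. To treat both objectives together, we add a weight $w_0\ge0$, which counts toward the total weight. The cost of a run is
$$w_0C_{\max}+\sum_j w_jC_j=\int_0^\infty W(t)\,dt,\qquad W(t)=w_0\mathbf 1[C_{\max}>t]+\sum_{j:\,C_j>t}w_j .$$
We write $\mathrm{cost}_I(\pi)$ for the expected cost of policy $\pi$ on instance $I$, and $\mathrm{OPT}(I)$ for its infimum. By averaging, deterministic policies give the same infimum. A normalized instance has $\mathrm{OPT}\le2$, since one can wait until time 1 and then run one operation at a time. The notation $O(\cdot)$ hides factors that depend only on $m$ and $\mu$.

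**Lemma 2.1 (monotonicity).** *Obtain $I'$ from $I$ by deleting jobs and replacing each size $X_o$ by $\varphi(X_o)$, where $0\le\varphi(x)\le x$. Every policy for $I$ yields a policy for $I'$ under which, in a suitable coupling, no job finishes later.*

For a closed set $G\subseteq[0,\infty)$ containing 0, let $\lfloor x\rfloor_G=\max(G\cap[0,x])$ and $\mathrm{gap}_G(x)=\sup_{0\le y\le x}(y-\lfloor y\rfloor_G)$.

**Lemma 2.2 (undoing a rounding).** *Every policy for the sizes $\lfloor X_o\rfloor_G$ yields a policy for the sizes $X_o$ that increases each completion time by at most $\sum_o\mathrm{gap}_G(X_o)$.*

A policy is *$K$-greedy* if, from time $K$ on, it never leaves a machine idle while that machine has an available operation. If $K\ge\max_j r_j$, such a policy has makespan at most $K+\sum_oX_o$. By convention, every policy acts greedily after an observation of probability zero, so it is defined for all sizes.

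**Lemma 2.3 (turning greedy).** *Let $I$ be normalized and $K\ge1$. Following a policy before time $K$ and acting greedily afterwards increases its expected cost by a factor of at most $1+1/K$.*

The constructions in Lemmas 2.2 and 2.3 use no randomness and preserve efficiency.

## 3 Interchangeability of Small Jobs

This section shows that, up to a small error, the optimum depends on the small jobs only through the total mass of each type.

### 3.1 Types and Twins

Let $1/\varepsilon\ge2$ be an integer, and put $H=\varepsilon^{-2}$ and $T=\varepsilon^{-3}$. Fix a rational $\theta\in(0,\varepsilon^3]$. The set of *big sizes* is
$$\mathcal B=\{\theta(1+\varepsilon)^i: i=0,1,2,\dots\}\cap[0,H].$$
Thus $|\mathcal B|=O(\varepsilon^{-1}\log(1/\theta))=O(1/\theta)$. Let $D=1+\mu(|\mathcal B|+1)$.

A *type* consists of:

- a release date in $\{0,\varepsilon,\dots,1\}$;
- a *shape*, which is a numbered list of operations with their machines and partial order;
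- a vector $u\in[0,1]^D$ whose coordinates are multiples of $\theta^3/D$.

Let $Q$ be $2^\mu$ times the number of types, and set
$$\eta=\theta^5/Q,\qquad \delta=\delta(\theta)=\eta^3 .$$
Sizes in $[0,\delta]$ are called *tiny*.

**Definition 3.1 (separated instance).** A normalized instance is *$\theta$-separated* if its release dates are multiples of $\varepsilon$, every possible size is tiny or big, and its jobs are divided as follows. At most $4/\theta$ jobs are *large*. Every other job $j$ is *small* and is assigned a *mass* $a_j>0$ with
$$w_j+\sum_{o\in j}\mathbb E X_o\le a_j\le\delta .$$
The masses sum to at most 3.

The *profile* of a small job $j$ lists $w_j$ and, for each of its operations $o$, the numbers
$$v_{o,0}=\mathbb E\big[X_o\mathbf 1[X_o\le\delta]\big],\qquad v_{o,s}=s\Pr[X_o=s]\quad(s\in\mathcal B).$$
We pad it with zeros to length $D$. The type of $j$ consists of its release date, its shape, and the vector $u$ obtained by dividing the profile by $a_j$ and rounding down. Hence $\|u\|_1\le1$, and the profile exceeds $a_ju$ by at most $\theta^3a_j$ in $\ell_1$-norm.

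**Definition 3.2 (twins).** Two $\theta$-separated instances are *twins* if they have the same $w_0$, the same large jobs, and the same total mass of small jobs of each type.

**Theorem 3.3.** *Let $I$ and $I'$ be twins, and let $\pi$ be a deterministic $(1/\varepsilon)$-greedy policy for $I$. There is a policy $\pi'$ for $I'$ with $\mathrm{cost}_{I'}(\pi')\le\mathrm{cost}_I(\pi)+O(\varepsilon)$. It is efficient if $\pi$ is.*

Let $o$ be an operation of a small job. Write $a_o$ for the mass of the job, $u_{o,s}$ for the coordinates of its type that belong to $o$, and $p_{o,s}=\Pr[X_o=s]$. We generate $X_o$ in two independent steps. First draw $Y_o$ from the law of $X_o$ conditioned on being tiny. Then replace it by $s\in\mathcal B$ with probability $p_{o,s}$. With $y_o=\mathbb E Y_o$, we have
$$\sum_{s\in\mathcal B}p_{o,s}\le\frac{a_o}{\theta},\qquad \sum_{s\in\mathcal B}\Big|p_{o,s}-\frac{a_ou_{o,s}}{s}\Big|\le\theta^2a_o, \tag{1}$$
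$$a_ou_{o,0}\le y_o\le a_o(u_{o,0}+2\theta^3),\qquad y_o\le\mathbb E X_o\le a_o. \tag{2}$$
Here (1) uses $s\ge\theta$. For (2), note that $y_o-v_{o,0}=y_o\Pr[X_o\in\mathcal B]\le\delta a_o/\theta\le\theta^3a_o$.

### 3.2 The Simulation

The policy $\pi'$ maintains a *virtual* run of $\pi$ on $I$ while scheduling the *real* jobs of $I'$. Some virtual operations are *linked* to real ones. A linked virtual operation has, by definition, the size of its real partner, even while that size is unknown.

The *stage* of a small job is the set of indices of its started operations. A *move* is the start of an operation of a small job, and its mass is the mass of the job. The move has *kind* $(c,S,\alpha)$ if a job of type $c$ at stage $S$ starts operation number $\alpha$. Real small jobs are *live* until we *set them aside*.

The *checkpoints* are the multiples of $\varepsilon$ and the virtual times at which a running big virtual operation reaches an age in $\mathcal B$. Virtual releases and big completions occur only at checkpoints.

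> **Algorithm 1: one round, beginning at virtual time $t$.**
>
> **1. Plan.** Let $t^+$ be the first checkpoint strictly after $t$. Tentatively continue the virtual run, giving each move $o$ a freshly sampled tiny size $Y_o$. Stop as soon as one of the following happens:
>
> - (a) the virtual clock reaches $t^+$, before any operation is started at that time;
> - (b) $\pi$ is about to start an operation of a large job;
> - (c) the moves of this plan have total mass at least $\eta/2$;
> - (d) all virtual jobs are finished.
>
> Let $x_e$ be the mass of the planned moves of kind $e$.
>
> **2. Select.** For each kind $e=(c,S,\alpha)$ in turn, pick live real jobs of type $c$ and stage $S$ that have not been picked in this round. Stop when none is left or the next would raise their total mass $x'_e$ above $x_e$. Put operation $\alpha$ of each of these jobs in the *batch*.
>
> **3. Execute.** Each machine runs its batch operations back to back. If one reaches age $\delta$ without finishing, it is big. It keeps running, and its machine starts no more of the batch. This step ends when every machine has finished its part or found a big operation.
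>
> **4. Update.**
>
> - If no big operation was found, the round is *clean*. Accept the whole plan.
> - If exactly one was found, let $e$ be its kind. Choose a planned move $o$ of kind $e$ with probability $a_o/x_e$. Accept the plan only up to and including the start of $o$, and link $o$ to the big real operation. Set aside all jobs of the batch.
> - If two or more were found, accept nothing and *fail*.
>
> **5. Synchronize.** Wait, if necessary, until the round has taken at least as much real time as the accepted virtual time. If the round is clean and ended by (b), start that operation in both runs, link the two copies, and wait a further $\delta$ units of real time.

Rounds that are not clean are *interrupted*. The simulation *succeeds* if all virtual jobs finish before virtual time $T$, and it fails if the virtual clock reaches $T$. After success or failure, $\pi'$ waits until nothing is running and every job is released. It then runs the remaining operations one at a time.

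### 3.3 Analysis

For a round, let $x=\sum_ex_e$ be the planned mass, so that $x\le\eta/2+\delta\le\eta$. Let $\sigma=\sum_e(x_e-x'_e)$ be the *shortfall*. In conditional probabilities, the *past* includes the sizes of all started operations, whether or not they have been observed.

**Claim 3.4.** *The policy $\pi'$ is feasible and uses only information it has observed. There are at most $N=O(1/\eta)$ rounds, of which at most $N_b=O(\theta^{-2})$ are interrupted. The planned masses sum to $O(1)$.*

*Proof.* Between rounds, the following statements hold by induction and Step 5.

- Real time is at least virtual time.
- Every running real operation is big and is linked to a virtual operation on the same machine.
- The real age of a linked operation is at least the virtual age of its partner.

So at each checkpoint we know which big virtual operations finish, and their real partners have already finished. The wait in Step 5 reveals the size of a large job's operation whenever it is tiny. No big operation finishes strictly between $t$ and $t^+$, so planning needs no unknown size.

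A machine used by the plan is not occupied by a big virtual operation, and is therefore idle in reality. A type used by the plan was released by time $t$. Each live job is idle and has at most one operation in the batch. That operation is available because the job has the same shape and stage as a virtual job that made the move. The same reasoning applies to the operation started in Step 5, since the earlier operations of its job are linked.

At most $m(T/\theta+1)=O(\theta^{-2})$ big virtual operations start before time $T$. This bounds the interrupted rounds. There are at most $T/\varepsilon+O(\theta^{-2})|\mathcal B|=O(\theta^{-3})$ clean rounds ending by (a), at most $4\mu/\theta$ ending by (b), and at most one ending by (d). The accepted moves have total mass at most $3\mu$, so at most $6\mu/\eta$ clean rounds end by (c). Finally, the planned masses sum to at most $3\mu+N_b\eta=O(1)$. ∎

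A real job makes at most one move per round, while a virtual job may make several. We next show that the real jobs still keep up. The *deficit* of kind $e$ is the mass of accepted virtual moves of kind $e$, minus the mass of real moves of kind $e$ in clean rounds. Deficits are nonnegative and never decrease.

**Claim 3.5.** *The final deficits sum to $O(\theta^3)$, and so do the shortfalls of all rounds.*

*Proof.* Fix a type $c$ and a stage $S$. Let $d_{\rm in}$ and $d_{\rm out}$ be the total deficits of the kinds entering and leaving $(c,S)$. For $S=\emptyset$, regard the whole type as having entered at the start, so that $d_{\rm in}=0$.

Say that a clean round *empties* $(c,S)$ if it picks every live job that was there when the round began. Consider the last such round. All real mass that entered $(c,S)$ before this round has, by its end, either left in a clean round or been set aside from $(c,S)$. The virtual mass that has left is at most the virtual mass that entered before this round, plus $\eta$. Thus, at the end of this round,
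$$d_{\rm out}\le d_{\rm in}+\eta+(\text{mass set aside from }(c,S)).$$
If there is no such round, we use this inequality at the start instead.

Each later clean round leaves a job at $(c,S)$ unpicked, so it adds at most $\mu\delta$ to $d_{\rm out}$. Over all pairs $(c,S)$, an interrupted round adds at most $\eta$ to the deficits and sets aside mass at most $\eta$.

Let $d_\ell$ be the total final deficit of the kinds with $|S|=\ell$, and let $d_{-1}=0$. There are at most $Q$ pairs $(c,S)$, so
$$d_\ell\le d_{\ell-1}+Q(\eta+N\mu\delta)+2N_b\eta=d_{\ell-1}+O(\theta^3).$$
As $\ell<\mu$, the first statement follows. The shortfall of a clean round equals the increase in total deficit, and that of an interrupted round is at most $\eta$. This gives the second statement. ∎

The *lag* is real time minus virtual time, measured between rounds. It never decreases. Let $\Lambda$ be the final lag plus the longest duration of Step 3.

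**Claim 3.6.** $\mathbb E\Lambda=O(\theta^3)$.

*Proof.* For a round, define
$$\xi=\sum_{i=1}^m\Bigg(\Big|\sum_{o\text{ planned on }i}(Y_o-y_o)\Big|+\Big|\sum_{o\text{ in the batch on }i}(Y_o-y_o)\Big|\Bigg).$$
Each inner sum is a stopped martingale, because an operation is chosen before its $Y_o$ is drawn. Since $\mathrm{Var}\,Y_o\le\delta y_o\le\delta a_o$, its second moment given the past is at most $\delta\eta=\eta^4$. Hence the sum of $\xi$ over all rounds has expectation at most $2mN\eta^2=O(\eta)$.

Step 3 always takes at most $\eta+\xi+\delta$ time. This bounds the increase in lag in an interrupted round.

Now consider a clean round and a machine $i$. By (2) and $x'_e\le x_e$, the sum of $y_o$ over the batch on $i$ exceeds the corresponding sum over the plan by at most $2\theta^3x$. The planned sizes on $i$ sum to at most the duration of the plan plus $\delta$, since only the last operation can extend beyond the plan. Including Step 5, the lag grows by at most $2\delta+2\theta^3x+\xi$. Summing and using Claim 3.4,
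$$\mathbb E\Lambda\le 2N\delta+O(\theta^3)+(N_b+1)(\eta+\delta)+O(\eta)=O(\theta^3).\qquad∎$$

**Claim 3.7.** *The simulation can be coupled with a true run of $\pi$ on $I$ so that, with probability $1-O(\theta^2)$, no failure occurs in Step 4 and the two runs of $\pi$ agree until the simulation ends.*

*Proof.* Condition on the past and on the plan of a round. The *result* of the round is "clean", "fail", or a pair $(o,s)$, meaning that the plan is cut at the move $o$ and this move receives the big size $s$.

A true run can be generated from the same plans. Make each planned move $o$ big of size $s$ with probability $p_{o,s}$, independently, and cut the plan at the first big move. Operations after the cut are unstarted and receive fresh sizes later. We compare the laws of the true and simulated results through the numbers $q(o,s)=a_ou_{o,s}/s$.

Let $\kappa=\eta/\theta$. By (1), the probabilities of big outcomes sum to at most $\kappa$, both in the plan and in the batch.

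The true probability of $(o,s)$ lies between $(1-\kappa)p_{o,s}$ and $p_{o,s}$. By (1), these probabilities are within $\kappa^2+\theta^2x$ of $q$ in $\ell_1$-norm.

For a move $o$ of kind $e$, the simulated probability of $(o,s)$ lies between $1-\kappa$ and $1$ times
$$\frac{a_o}{x_e}\sum_{o'\text{ in the batch, of kind }e}p_{o',s}.$$
All moves of kind $e$ have the same type coordinates. By (1), these probabilities are therefore within $\kappa^2+\theta^2x$ of the numbers $q(o,s)\,x'_e/x_e$. Those are within $\sigma/\theta$ of $q$, because $\sum_{s\in\mathcal B}u_{o,s}/s\le1/\theta$. The probability of "fail" is at most $\kappa^2$.

So the two laws have total variation distance $O(\kappa^2+\theta^2x+\sigma/\theta)$. Operations of large jobs have the same law in both runs. Couple the results optimally in each round, and let the true run continue independently after the first disagreement. By Claims 3.4 and 3.5, the distances along any execution sum to $O(N\kappa^2+\theta^2)=O(\theta^2)$. ∎

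*Proof of Theorem 3.3.* Let $Z'$ be the total size of the real operations that are unstarted when the simulation ends. Their sizes are independent of the past.

Suppose that the simulation succeeds, with virtual makespan $C<T$. Let $W$ and $W'$ be the unfinished-weight functions of the virtual and real runs. Fix $t<C$ and consider the rounds that begin by virtual time $t$. They contain all virtual moves made by time $t$, and their batches end by real time $t+\Lambda$.

Hence, for each type, the real unfinished mass at time $t+\Lambda$ exceeds the virtual unfinished mass at time $t$ by at most the deficits entering the final stage. The weight of a small job $j$ is determined by its mass and type up to $\theta^3a_j$. A large job finishes in reality at most $\Lambda$ later than in the virtual run. Claim 3.5 now gives
$$W'(t+\Lambda)\le W(t)+O(\theta^3)\qquad\text{for }0\le t<C .$$

The simulation ends by real time $C+\Lambda$. At its end nothing is running, and all jobs are released because twins have the same set of release dates. Since $W'\le1$, the real cost is at most
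$$(\text{virtual cost})+\Lambda+O(\theta^3T)+Z'. \tag{3}$$
The unfinished real jobs have mass $O(\theta^3)$ by Claim 3.5, so here $Z'$ has conditional expectation $O(\theta^3)$.

Whether or not the simulation succeeds, the real cost is at most $T+\Lambda+H+Z'$, and $Z'$ has conditional expectation at most 1.

Let $Z$ be the total size in the true run. Then $\mathbb EZ\le1$ and $\mathrm{Var}\,Z\le H$, and the true makespan is at most $1/\varepsilon+Z$. Its second moment is $O(\varepsilon^{-2})$, so it is at least $T$ with probability $O(\varepsilon^4)$. By Claim 3.7, with probability $1-O(\theta^2+\varepsilon^4)$ the simulation succeeds and the virtual cost equals the cost of the true run. We use (3) on this event and the general bound elsewhere:
$$\mathrm{cost}_{I'}(\pi')\le\mathrm{cost}_I(\pi)+\mathbb E\Lambda+O(\theta^3T)+O\big(T(\theta^2+\varepsilon^4)\big)=\mathrm{cost}_I(\pi)+O(\varepsilon).$$
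Each round requires one partial run of $\pi$ and an efficient selection of the batch. ∎

## 4 PTAS

We first prove an additive guarantee.

**Proposition 4.1.** *For a normalized instance $I$ and $\varepsilon>0$, one can efficiently compute an efficient policy of expected cost at most $\mathrm{OPT}(I)+\varepsilon$.*

It suffices to achieve error $O(\varepsilon)$ when $1/\varepsilon\ge2$ is an integer. Starting from $I_0=I$, Section 4.1 bounds the sizes, Section 4.2 makes the instance separated, and Section 4.3 merges the small jobs. Section 4.4 solves the resulting instance. Section 4.5 turns the additive guarantee into a multiplicative one.

### 4.1 Bounding the Sizes (Reducing $I_0$ to $I_1$)

Recall that $H=\varepsilon^{-2}$. Let $b_o=\mathbb E[X_o\mathbf 1[X_o\ge H]]$, and let $\hat X_o$ have the law of $X_o$ conditioned on $X_o<H$. In $I_1$, operation $o$ has size $H$ with probability $b_o/H$ and size $\hat X_o$ otherwise. Since $b_o/H\ge\Pr[X_o\ge H]$, its expected size does not increase. Thus $I_1$ is normalized.

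**Lemma 4.2.** *Every $(1/\varepsilon)$-greedy policy $\pi$ satisfies $|\mathrm{cost}_{I_0}(\pi)-\mathrm{cost}_{I_1}(\pi)|=O(\varepsilon)$.*

### 4.2 Separating the Scales (Reducing $I_1$ to $I_2$)

In this subsection $X_o$ denotes sizes in $I_1$. Give job $j$ the mass $a_j=w_j+\sum_{o\in j}\mathbb EX_o+1/n$. The masses are positive and sum to at most 3. Let $\theta_0=\varepsilon^3$ and $\theta_{k+1}=\delta(\theta_k)$, and define
$$L_k=\sum_o\mathbb E\big[\min(X_o,\theta_k)\,\mathbf 1[X_o>\theta_{k+1}]\big]+\sum_{j:\ \theta_{k+1}<a_j\le\theta_k}a_j .$$
Since $\theta_{k+1}\le\theta_k/2$, every $x\ge0$ satisfies $\sum_k\min(x,\theta_k)\mathbf 1[x>\theta_{k+1}]\le3x$. Hence $\sum_kL_k\le6$, and some $k<\varepsilon^{-2}$ has $L_k\le6\varepsilon^2$. Fix such a $k$, and put $\theta=\theta_k$ and $\delta=\theta_{k+1}$.

We obtain $I_2$ as follows.

1. Declare large every job of mass above $\theta$, and also one job with the latest release date.
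2. Delete all other jobs of mass above $\delta$. The remaining ones are small.
3. Round release dates up to multiples of $\varepsilon$, and round sizes down to $G=[0,\delta]\cup\mathcal B$.

The instance $I_2$ is $\theta$-separated.

**Lemma 4.3.** *We have $\mathrm{OPT}(I_2)\le\mathrm{OPT}(I_1)+\varepsilon$. Conversely, every $(1/\varepsilon)$-greedy policy $\pi$ for $I_2$ yields a policy for $I_1$ of expected cost at most $\mathrm{cost}_{I_2}(\pi)+O(\varepsilon)$, which is efficient if $\pi$ is.*

### 4.3 Merging the Small Jobs (Reducing $I_2$ to $I_3$)

Consider a type with vector $u$ and total mass $M>0$ in $I_2$. Replace its jobs by $\lceil M/\delta\rceil$ identical jobs of mass $a=M/\lceil M/\delta\rceil\le\delta$. They have the same release date and shape, and their profile is exactly $au$.

Such jobs exist. Give operation $o$ the size $s\in\mathcal B$ with probability $au_{o,s}/s$. These probabilities have a sum $p\le a/\theta<1$. With the remaining probability, give it the size $z=au_{o,0}/(1-p)$. This size is tiny, because $(1-p)z+p\delta\le a\|u\|_1\le\delta$.

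Types were rounded down, so the total weight and total expected size do not increase. The resulting instance $I_3$ is a twin of $I_2$, and it has $n_0\le4/\theta+3/\delta+Q$ jobs.

*Proof of Theorem 1.1.* By Lemma 2.3, restricting to deterministic $(1/\varepsilon)$-greedy policies changes the optimum of a normalized instance by $O(\varepsilon)$. Apply Lemma 4.2, Lemma 4.3, and Theorem 3.3 in both directions. This shows that the optima of $I_0,I_1,I_2,I_3$ differ by $O(\varepsilon)$. Take $I'=I_3$ and rescale $\varepsilon$. ∎

### 4.4 Solving the Kernel

**Lemma 4.4.** *One can efficiently compute an efficient deterministic policy for $I_3$ of expected cost at most $\mathrm{OPT}(I_3)+O(\varepsilon)$.*

*Proof of Proposition 4.1.* Start from the policy of Lemma 4.4. Transfer it to $I_2$ by Theorem 3.3, then to $I_1$ by Lemma 4.3, and then to $I_0$ by Lemma 4.2. Before each transfer, make it $(1/\varepsilon)$-greedy by Lemma 2.3. Each step loses $O(\varepsilon)$ and preserves efficiency. Finally, $\mathrm{OPT}(I_3)\le\mathrm{OPT}(I_0)+O(\varepsilon)$. ∎

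### 4.5 Obtaining the PTAS

The last ingredient assigns a time scale to each job of an arbitrary instance.

**Lemma 4.5.** *In polynomial time one can compute numbers $\rho_j\ge r_j$ such that*

1. *$\sum_jw_j\rho_j\le(\mu+1)\mathrm{OPT}$, and*
2. *for every $t\ge0$, the jobs with $\rho_j\le t$ have total expected size at most $mt$.*

*Proof of Theorem 1.2.* For the makespan, let $P=\max\{\max_jr_j,\sum_o\mathbb EX_o\}$. Then $P\le m\cdot\mathrm{OPT}$. The case $P=0$ is trivial. Otherwise, divide all times by $P$ and apply Proposition 4.1 with error $\varepsilon/m$.

Now consider weighted completion time, and assume that $1/\varepsilon\ge2$ is an integer. Jobs with $\rho_j=0$ are released at time 0 and have size 0, so we finish them at once.

Let $h=\varepsilon^{-2}$. For an offset $\beta\in\{0,\dots,h-1\}$ and $k\in\mathbb Z$, put
$$t_k=2^{\beta+kh},\qquad J_k=\{j:t_k<\rho_j\le t_{k+1}\}.$$
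Suppose $2^{\ell-1}<\rho_j\le2^\ell$. As $\beta$ varies, the left endpoint of the group of $j$ takes each of the values $2^{\ell-1},\dots,2^{\ell-h}$ once. Their average is at most $2\rho_j/h$. By trying all offsets, we therefore find one with
$$\sum_kt_k\,w(J_k)\le2\varepsilon^2(\mu+1)\,\mathrm{OPT}. \tag{4}$$

Measure time in units of $mt_{k+1}$ and weight in units of $w(J_k)$, leaving the weights unchanged if they are all zero. By Lemma 4.5, the group $J_k$ is then a normalized instance. Apply Proposition 4.1 with error $2^{-h}$, followed by Lemma 2.3 with $K=1/\varepsilon$. In the original units, we obtain a policy $\pi_k$ with
$$\mathrm{cost}_{J_k}(\pi_k)\le(1+\varepsilon)\big(\mathrm{OPT}(J_k)+m\,t_k\,w(J_k)\big)$$
and expected makespan at most $2mt_{k+1}/\varepsilon$.

Run the policies of the nonempty groups in increasing order of $k$. Each begins, with its clock set to zero, when the previous one finishes. This respects all release dates. The expected time at which $\pi_k$ begins is at most $\sum_{k'<k}2mt_{k'+1}/\varepsilon\le4mt_k/\varepsilon$.

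By Lemma 2.1, every policy pays at least $\mathrm{OPT}(J_k)$ in expectation for the jobs of $J_k$. Thus $\sum_k\mathrm{OPT}(J_k)\le\mathrm{OPT}$. By (4), the total expected cost is at most
$$(1+\varepsilon)\,\mathrm{OPT}+O(1/\varepsilon)\sum_kt_k\,w(J_k)=(1+O(\varepsilon))\,\mathrm{OPT}.$$
There are at most $n$ nonempty groups. Rescaling $\varepsilon$ completes the proof. ∎

## A Missing Proofs of Section 2

*Proof of Lemma 2.1.* Simulate the policy for $I$, starting each retained operation when that policy does. Sample the sizes of deleted operations privately. When a retained operation finishes, sample $X_o$ conditioned on the observed value of $\varphi(X_o)$, and let the simulated operation last for $X_o$. Before that moment the simulated operation is certainly still running, so no information is needed early. The simulated run has the correct law. ∎

*Proof of Lemma 2.2.* Run the given policy on a virtual clock that advances with real time except during pauses. Start each operation when the policy does.

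Suppose that the virtual age of $o$ reaches a possible value $z$ of $\lfloor X_o\rfloor_G$. Let $x$ be the largest point in the support of $X_o$ with $\lfloor x\rfloor_G=z$. Pause until $o$ has finished or its real age is at least $x$. We then know whether $\lfloor X_o\rfloor_G=z$. If so, the real operation has finished. Real time is never behind virtual time, so the schedule is feasible.

During this pause, the real age $y$ of $o$ lies in $[z,\min(x,X_o)]$. Thus $\lfloor y\rfloor_G=z$, and the real age exceeds the virtual age by at most $\mathrm{gap}_G(X_o)$. This difference is the total length of all pauses since $o$ started. So the pauses caused by $o$ have total length at most $\mathrm{gap}_G(X_o)$. ∎

*Proof of Lemma 2.3.* Consider the state at time $K$, before any operation is started at that time. Let $Z$ be the total size of the unstarted operations. Given the history, $Z$ has expectation at most 1.

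For an unfinished job $j$, consider the running operations that belong to $j$ or occupy a machine on which $j$ has an unstarted operation. Let $F_j$ be the maximum of $K$ and their completion times. The original policy has $C_j\ge F_j$.

Under the greedy continuation, consider a time after $F_j$ at which $j$ is unfinished. Either $j$ is running, or it has an available operation whose machine is busy. In both cases, an operation counted in $Z$ is running. Hence $j$ finishes by $F_j+Z$.

Let $U$ be the unfinished weight at time $K$, including $w_0$ if some job is unfinished. The cost increases by at most $UZ$, which has expectation at most $\mathbb EU$. The original cost is at least $KU$, and the lemma follows. ∎

## B Missing Proofs of Section 4

*Proof of Lemma 4.2.* Put $K=1/\varepsilon$, and call a size *huge* if it is at least $H$. In either instance, generate the size of $o$ by drawing $\hat X_o$ and then, independently, possibly replacing it by a huge value. The law of $\hat X_o$ and the contribution $b_o$ of huge values to the mean are the same in both instances. The probabilities of huge sizes sum to at most $\sum_ob_o/H\le1/H$.

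Consider the run of $\pi$ with sizes $\hat X$. Let $\hat c$ be its cost and $\hat Z=\sum_o\hat X_o$, so $\mathbb E\hat Z\le1$. Say that $o$ *blocks* job $j$ if, when $o$ is about to start, $j$ has an unfinished operation on the machine of $o$. In particular, $o$ blocks its own job. Let $\Gamma_o$ be $w_0$ plus the weight of the jobs blocked by $o$, and define
$$\Phi=\mathbb E\hat c+\sum_ob_o\,\mathbb E\Gamma_o\le K+2 .$$
This number is the same for both instances. We show that each expected cost is within $(K+2)/H=O(\varepsilon)$ of it.

If no size is huge, the cost is $\hat c$. If only $o$ is huge, the actual run agrees with the run on $\hat X$ until $o$ starts. No job blocked by $o$ finishes before $o$, so the cost is at least $X_o\Gamma_o$. By independence, the expected cost is at least $(1-1/H)\Phi$.

For the upper bound, suppose again that only $o$ is huge, and let $j$ be a job it does not block. At any time after $K$ at which $j$ is unfinished, either $j$ is running or the machine of an available operation of $j$ is busy. The running operation in question is not $o$. Thus $C_j\le K+\hat Z$. All other jobs finish by $K+\hat Z+X_o$, so the cost is at most $K+\hat Z+X_o\Gamma_o$.

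If several sizes are huge, the cost is at most $K+\hat Z$ plus their sum. Given that $o$ is huge, another size is huge with probability at most $1/H$. The expected cost is therefore at most
$$\mathbb E\hat c+\frac{K+1}{H}+\sum_ob_o\,\mathbb E\Gamma_o+\frac1H\sum_ob_o\le\Phi+\frac{K+2}{H}.\qquad∎$$

*Proof of Lemma 4.3.* For the first statement, apply Lemma 2.1 and delay the whole policy by $\varepsilon$.

For the converse, note that every $x\le H$ satisfies
$$\mathrm{gap}_G(x)\le\min(x,\theta)\,\mathbf 1[x>\delta]+\varepsilon x .$$
By Lemma 2.2, we can run $\pi$ on the retained jobs of $I_1$ with an expected delay of at most $L_k+\varepsilon=O(\varepsilon)$. Since $\pi$ is $(1/\varepsilon)$-greedy, this part has expected makespan $O(1/\varepsilon)$.

Then run the deleted jobs, one operation at a time. They are all released, because a job with the latest release date has finished. Their total weight and total expected size are each at most $L_k\le6\varepsilon^2$. So they add at most $6\varepsilon^2$ to the expected makespan and $O(\varepsilon)$ to the expected weighted completion time. ∎

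*Proof of Lemma 4.4.* Let $g=\varepsilon/(\mu n_0)$. Obtain $I_4$ from $I_3$ by rounding all sizes down to multiples of $g$. The release dates are already such multiples, and $\mathrm{OPT}(I_4)\le\mathrm{OPT}(I_3)$ by Lemma 2.1.

Given a policy for $I_4$, round all its start times down to multiples of $g$. An operation finishes before time $(\ell+1)g$ in the original run exactly when it finishes by time $\ell g$ in the new one. So at time $\ell g$ we can determine and carry out, in order, all decisions that the original policy makes in $[\ell g,(\ell+1)g)$. The new policy is feasible and costs no more. By Lemma 2.3, we may also make it $(1/\varepsilon)$-greedy at a loss of $O(\varepsilon)$. Its start times remain multiples of $g$.

Policies of this form finish by time $1/\varepsilon+\mu n_0H$. They are the policies of a finite acyclic Markov decision process. A state records the time and, for each operation, whether it is unstarted, finished, or running with a given age. An action starts one operation or advances the clock by $g$.

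The number of states is bounded by a function of $\varepsilon$, so backward induction efficiently finds an optimal deterministic policy of this form. Lemma 2.2 transfers it to $I_3$ with a delay of at most $\mu n_0g=\varepsilon$.

For the size of this computation, note that $\log(1/\theta_{k+1})=O(\varepsilon^{-1}\log^2(1/\theta_k))$ and $k<\varepsilon^{-2}$. Hence $n_0$ is at most triply exponential in $\varepsilon^{-2}$, and the number of states is exponential in a polynomial of $n_0/\varepsilon$. ∎
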